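# Contactomorphisms of spheres and trivalent graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The contactomorphism group of the standard 3-sphere retracts onto $\mathrm U(2)$. We prove that the corresponding statement fails in every higher dimension. For each odd $d\ge5$, the contactomorphism group of the standard $S^d$ has nonzero rational homotopy in infinitely many degrees, with ranks bounded below by trivalent graph homology. We also show that every closed contact manifold of dimension at least 11 has classes of infinite order in the higher homotopy groups of its contactomorphism group.

## 1. Introduction

We ask whether the following result has an analogue in higher dimensions.

**Theorem** (Eliashberg [El], Eliashberg–Mishachev [EM2]; see also [CS]). *The inclusion $\mathrm U(2)\to\mathrm{Cont}(S^3)$ is a homotopy equivalence.*

Contact structures are cooriented, contactomorphisms preserve the coorientation, and $S^d$ and $\mathbf R^d$ carry their standard structures. For $d=2n+1$ there is an inclusion

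$$\mathrm U(n+1)\to \mathrm{Cont}(S^d). \tag{1}$$

Casals and Spáčil showed that it is homotopically essential [CS]. We show that it is an equivalence for no $d\ge5$.

### 1.1. Graphs

Let $\mathcal A_k$ be the rational vector space spanned by connected, vertex-oriented trivalent graphs with $2k$ vertices, modulo the AS and IHX relations. Its dimension for $k=2,3,\dots,8$ is $1,1,2,2,3,4,5$. It is nonzero for every $k\geq 2$, because the $\mathfrak{so}(3)$ weight system does not vanish on the tetrahedron or on a prism.

**Theorem A.** *Let $d=2n+1\ge5$, let $k\ge2$, and put $j=k(d-3)-1$.*

1. *The cokernel of $\pi_j\mathrm U(n+1)\otimes\mathbf Q\to\pi_j\mathrm{Cont}(S^d)\otimes\mathbf Q$ has dimension at least $\dim\mathcal A_k$. In particular, $\mathrm{Cont}(S^d)$ is not weakly equivalent to a finite-dimensional complex.*
2. *Let $Y$ be a contact $d$-manifold whose underlying manifold is a nonempty open subset of a homotopy sphere, or is finitely covered by a homotopy sphere. Then the image of $\pi_j\mathrm{Cont}_c(Y)\otimes\mathbf Q\to\pi_j\mathrm{Diff}_c(Y)\otimes\mathbf Q$ has dimension at least $\dim\mathcal A_k$.*

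The subscript $c$ means compact support. Part (2) makes no assumption on the contact structure.

**Example.** Every odd homotopy group of $\mathrm{Cont}(S^5)$ from $\pi_3$ onwards contains a class of infinite order, no nonzero multiple of which is unitary.

### 1.2. Contact transformations

Contact transformations play two roles in the work of Jin and Treumann [JT]. Their germs, whose homotopy theory is that of linear groups, give rise to the sheaf of brane structures. Global homogeneous Hamiltonian isotopies, through the kernels of [GKS], give Hamiltonian invariance. The isotopies are taken there with the discrete topology. To work in families one needs to understand the global group.

For $\mathbf R^m$, the group of horizontally compactly supported homogeneous symplectomorphisms of $T^*\mathbf R^m\setminus 0$ is $\mathrm{Cont}_c(S^*\mathbf R^m)$. Since $\mathbf R^m\times S^{m-1}$ is an open subset of $S^{2m-1}$, Theorem A gives the following.

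**Corollary.** *For $m\ge3$ this group has nonzero rational homotopy in infinitely many degrees.*

This includes $m=3$, where $\mathrm{Diff}_c(\mathbf R^3)$ is contractible.

### 1.3. The $J$-homomorphism

In [JT] the brane obstruction is described by the $J$-homomorphism. Vector bundles in the kernel of $J$ give a second source of contactomorphisms, and these can be detected on any closed manifold.

**Theorem B.** *Let $Y$ be a closed contact manifold of dimension $d$, and let $k\ge1$ satisfy $8k+3\le d$. Then $\pi_{4k-1}\mathrm{Cont}(Y)$ contains a class whose image in $\pi_{4k-1}\mathrm{Diff}(Y)$ has infinite order.*

Thus in dimensions 11 and higher, the identity component of $\mathrm{Cont}(Y)$ is never contractible and never has the homotopy type of a torus.

### 1.4. The method

Both theorems are proved by building a bundle of Weinstein cobordisms whose lower end is a trivial bundle. Each fiber is flexible and smoothly a product, so its upper end is contactomorphic to its lower end. The upper ends therefore form a bundle of copies of the original contact manifold. We arrange that this bundle is smoothly nontrivial.

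The attaching spheres are prescribed smoothly and then made isotropic by an $h$-principle. For Theorem A they are Legendrian, and we need them to move independently, in pairwise disjoint open sets. Lemma 3.2 achieves this.

### 1.5. Precedents

The smooth bundles behind Theorem A are Watanabe's [Wa], and they are detected by Kontsevich's configuration space integrals. The idea of reading Watanabe's surgeries as handle attachments in an $h$-cobordism is due to Botvinnik and Watanabe [BW], who applied it to positive scalar curvature. Lemma 3.2 is a version of their argument.

The smooth bundles behind Theorem B are Hatcher's, in the form given by Igusa [Ig1, Ig2]. For spheres they represent the classes of Farrell and Hsiang [FH]. They were applied to scalar curvature in [BHSW]. In our arguments Weinstein surgery takes the place that Gromov–Lawson surgery has in [BW] and [BHSW].

Courte [Co] used flexible Weinstein $h$-cobordisms to produce contact manifolds with symplectomorphic symplectizations. Eliashberg and Kragh have announced in lectures that stable $h$-cobordism spaces contribute to the homotopy of spaces of high-dimensional Legendrian unknots. Theorem B is close in spirit to that work.

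Fernández and Gironella [FG] found classes of infinite order for certain overtwisted spheres. Casals, Keating and Smith [CKS] found smoothly exotic symplectomorphisms of discs with an overtwisted concave end. We know of no published result deciding whether (1) is an equivalence when $d\geq5$.

### 1.6. Questions

**1.6.1. Low degrees.** Our classes have degree at least 3, and we prove nothing about $\pi_0$. Does the theta graph, the omitted case $k=1$, give a non-unitary class in $\pi_1\mathrm{Cont}(S^5)$?

**1.6.2. Smoothly trivial families.** All our classes are detected in the diffeomorphism group. Is there a rational kernel in $\pi_*\mathrm{Cont}_c(\mathbf R^d)\to\pi_*\mathrm{Diff}_c(\mathbf R^d)$, and can sheaves of spectra detect it?

**1.6.3. Other manifolds.** The classes of Theorem A can be placed in a Darboux ball of any contact manifold. Do infinitely many of them always survive?

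## 2. Bundles of contact manifolds

Throughout, $d=2n+1\ge5$. Parameter spaces $B$ are closed connected manifolds.

### 2.1. Classifying maps

Let $E\to B$ be a smooth bundle with closed fibers and a smoothly varying fiberwise contact structure. Gray's argument corrects any connection to one whose parallel transport preserves the contact structures. No correction is made on an open set where the connection already preserves them. So if one fiber is $Y$, the bundle is classified by a map $B\to B\mathrm{Cont}(Y)$.

Suppose that $Y=S^d$ and that $E$ contains the product of $B$ with a Darboux ball. After shrinking, any two Darboux charts of $S^d$ differ by a contactomorphism. The complement of a point in $S^d$ is the standard $\mathbf R^d$ [Ge, §§2.1, 2.6]. We therefore get a map $B\to B\mathrm{Cont}_c(\mathbf R^d)$. It lifts the classifying map $B\to B\mathrm{Diff}_c(\mathbf R^d)$ of the underlying smooth bundle.

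### 2.2. From homology to homotopy

**Lemma.** *Let $z\in\pi_m B\mathrm{Diff}_c(\mathbf R^d)\otimes\mathbf Q$. If the Hurewicz image of $z$ comes from $H_m(B\mathrm{Cont}_c(\mathbf R^d);\mathbf Q)$, then $z$ comes from $\pi_mB\mathrm{Cont}_c(\mathbf R^d)\otimes\mathbf Q$.*

*Proof.* Regard $\mathbf R^d$ as the Heisenberg group. Left translations and the dilations $\delta_t(x,y,u)=(tx,ty,t^2u)$ are contactomorphisms. Let
$$Q=\{(|x|^2+|y|^2)^2+u^2<1\}.$$
Conjugating compact families by dilations shows that $\mathrm{Cont}_c(Q)\to\mathrm{Cont}_c(\mathbf R^d)$ is a weak equivalence. The same holds for diffeomorphisms.

Consider $r$-tuples of embeddings $Q\to Q$ with disjoint images, each a dilation followed by a translation. Such a tuple defines a homomorphism $\mathrm{Cont}_c(Q)^r\to\mathrm{Cont}_c(Q)$, and likewise for diffeomorphisms. The space of tuples is connected, since the images can be shrunk and then moved. Hence
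$$B\mathrm{Cont}_c(Q)\to B\mathrm{Diff}_c(Q)$$
is an $H$-map of connected, homotopy associative $H$-spaces.

By the Milnor–Moore theorem [MM, Appendix], the rational homology of such a space is the enveloping algebra of its rational homotopy, and the Hurewicz map identifies the homotopy with the primitives. Let $\mathfrak h$ be the image of our map on rational homotopy. The image on homology is then $U(\mathfrak h)$, whose primitives are $\mathfrak h$. The Hurewicz image of $z$ is primitive, so $z\in\mathfrak h$. ∎

### 2.3. Handles

A Weinstein handle of index $r\le n+1$ is modelled on $T^*\mathbf R^r\times\mathbf C^{n+1-r}$ and has symmetry group $\mathrm O(r)\times\mathrm U(n+1-r)$. It is attached along an isotropic $(r-1)$-sphere, using an identification of the conformal symplectic normal bundle with $\mathbf C^{n+1-r}$. The isotropic neighborhood theorem holds with parameters. So a family of attaching data gives a bundle of Weinstein cobordisms, whose upper ends form a bundle as in §2.1.

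We use two results from [CE].

**(H1)** [CE, Proposition 12.21]. For $1\le r\le n+1$, a Weinstein homotopy supported near any given point of the trivial cobordism creates a cancelling pair of handles of indices $r-1$ and $r$.

**(H2)** [CE, Corollary 14.2]. A flexible Weinstein cobordism of dimension at least 6 that is diffeomorphic to a product is homotopic to a Weinstein cobordism without critical points. In particular its two ends are contactomorphic.

A cobordism is flexible if it is built from subcritical handles, followed by critical handles attached along a loose Legendrian link. A link is loose if each component has a loose chart disjoint from the other components.

### 2.4. Formal embeddings

A *formal isotropic embedding* is an embedding $f$ together with a homotopy $F_t$ of bundle monomorphisms over $f$, such that $F_0=df$ and $F_1$ has isotropic image in the contact distribution.

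A formal Legendrian embedding of $S^n$ in $Y$ determines a normal framing, up to a contractible choice. Indeed, $F_1$ identifies $f^*TY$ with the restriction of $TJ^1S^n$ to the zero section. The zero section has normal bundle $T^*S^n\oplus\mathbf R=\mathbf R^{n+1}$, and we transport this framing back along $F_t$. For a genuine Legendrian this is the framing used to attach a handle. Consequently, surgery on formally isotopic families produces isomorphic smooth bundles.

We use three further results. In the first two, $D^m$ is a disc of parameters.

**(H3)** Gromov [EM1, §12.4]. Consider a $D^m$-family of formal isotropic embeddings of a closed manifold of dimension less than $n$ in a contact $d$-manifold. If it is genuine over $\partial D^m$, then it is formally isotopic, relative to $\partial D^m$, to a genuine family.

**(H4)** Murphy [Mu, Appendix A]. The same conclusion holds for formal Legendrian embeddings of $S^n$, $n\ge2$, provided the family has a fixed loose chart. This means that there is an open set $U$ whose preimage is the same disc for all parameters, and that on this disc the family is one fixed genuine Legendrian, forming a loose chart in $U$.

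**(H5)** [Mu], [CE, Chapter 7]. Let $n\ge2$. Inside an arbitrarily small ball about any one of its points, a Legendrian can be changed by a formal isotopy to a Legendrian having a loose chart in that ball.

## 3. Graph surgery along Legendrians

Fix $k\ge2$ and a connected trivalent graph $\Gamma$ with $2k$ vertices and no loop edges. Such graphs span $\mathcal A_k$. Put
$$B=\prod_{v}S^{n-1},$$
with one factor for each vertex. Then $\dim B=k(d-3)$. Write $s_0$ for the base point of $S^{n-1}$.

### 3.1. Watanabe's bundles

The *Borromean family* $\beta_s$, $s\in S^{n-1}$, is a family of framed string links, each consisting of three $n$-discs in $D^{2n+1}$. The link $\beta_{s_0}$ is trivial. The family is Brunnian: forgetting any one component gives a null-homotopic family.

Let $V_s$ be the exterior of $\beta_s$. The framings identify $\partial V_s$ with $\partial V_{s_0}$. The handlebody $V_{s_0}$ is a regular neighborhood of a *Y-graph*, which consists of the three meridian $n$-spheres, called leaves, joined by arcs to a central point.

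Embed $\Gamma$ in $\mathbf R^d$, and replace the middle of each edge by a Hopf link of two $n$-spheres. This produces $2k$ disjoint Y-graphs. For $(s_v)\in B$, replace the neighborhood of the Y-graph at $v$ by $V_{s_v}$. The result is a bundle $E^\Gamma\to B$ with fiber $\mathbf R^d$, trivialized at infinity.

**Theorem** (Watanabe [Wa]; see also [BW]). *For odd $d\ge5$ and $k\ge2$, the Kontsevich classes define a linear map*
$$Z_k:\pi_{k(d-3)}B\mathrm{Diff}_c(\mathbf R^d)\otimes\mathbf Q\to\mathcal A_k\otimes\mathbf R .$$
*The class of $E^\Gamma$ in $H_{k(d-3)}(B\mathrm{Diff}_c(\mathbf R^d);\mathbf Q)$ is the Hurewicz image of a class $z_\Gamma$, and $Z_k(z_\Gamma)$ is a nonzero scalar multiple of $[\Gamma]$.*

### 3.2. One moving sphere for each vertex

Let $Y_1$ be the connected sum of $\mathbf R^d$ with $2k$ copies of $S^n\times S^{n+1}$, indexed by the vertices.

**Lemma.** *There are pairwise disjoint, relatively compact open sets $O_v\subset Y_1$, and families $a_v(s)$, $s\in S^{n-1}$, of framed embeddings of $S^n$ in $O_v$, with the following properties.*

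1. *The sphere $a_v(s_0)$ is $S^n\times\{\mathrm{pt}\}$ in the summand indexed by $v$.*
2. *Outside a disc $D\subset S^n$, the framed embedding $a_v(s)$ is independent of $s$.*
3. *Surgery on $\bigcup_v a_v(s_v)$, for $(s_v)\in B$, gives $E^\Gamma$.*

*Proof.* In disjoint balls of $\mathbf R^d$, place one standardly framed Hopf link of $n$-spheres for each edge of $\Gamma$. Label its two components by the two half-edges. Choose disjoint balls $N_v$ such that $N_v$ meets the link in a trivial string link, formed by one disc from each of the three components labelled at $v$.

Surgery on a Hopf link in $S^d$ gives $S^d$ again, and the two meridians form a Hopf link in the result. This follows from the decomposition $S^d=(S^n\times D^{n+1})\cup(D^{n+1}\times S^n)$. So surgery on our whole link gives $\mathbf R^d$. In this new $\mathbf R^d$, the exteriors of the string links in the $N_v$ are neighborhoods of Y-graphs, whose leaves are Hopf linked according to $\Gamma$. Therefore $E^\Gamma$ is obtained by inserting $\beta_{s_v}$ in each $N_v$ and doing surgery on the resulting link.

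Any $i$ vertices are incident to at least $3i/2$ edges. By Hall's theorem we can choose an edge $e(v)$ at each vertex $v$, with all the $e(v)$ distinct. Let $A_v$ be the component labelled by the half-edge of $e(v)$ at $v$.

By the Brunnian property and isotopy extension, the family in $N_v$ is homotopic to one in which only $A_v$ moves. The homotopy does not change the isomorphism class of the bundle.

Now do surgery on all the components other than the $A_v$. These components are independent of the parameters. The Hopf links of the unchosen edges cancel. Because the $e(v)$ are distinct, exactly one component of each chosen Hopf link is surgered. This surgery creates a summand $S^n\times S^{n+1}$, in which the remaining component $A_v$ is $S^n\times\{\mathrm{pt}\}$. The result is $Y_1$.

To define $O_v$, remove from the interior of $N_v$ the closed tubes around its two stationary components, and add a thin open tube around $A_v$. Since $A_v$ misses $N_w$ for $w\ne v$, these sets are pairwise disjoint. ∎

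### 3.3. Making the spheres Legendrian

Let $q:B\to B$ be the product of based maps of degree 2 on the factors.

**Proposition.** *The classifying map of $q^*E^\Gamma$ lifts, up to homotopy, to $B\mathrm{Cont}_c(\mathbf R^d)$.*

*Proof.* Compactify $Y_1$ to $\overline Y_1$ by adding a point $\infty$.

*Step 1: the base point.* Use (H1) to create $2k$ disjoint pairs of handles, of indices $n$ and $n+1$, in the trivial cobordism on $S^d$. Do this away from a Darboux ball about $\infty$. The level between the two sets of handles is a contact manifold containing $2k$ Legendrian attaching spheres.

Smoothly, this is the standard picture of $2k$ births: a connected sum of $S^d$ with $2k$ copies of $(S^n\times S^{n+1},\,S^n\times\{\mathrm{pt}\})$. The parametrizations and framings of the spheres can be matched with those of the $a_v(s_0)$. For this, use diffeomorphisms
$$(x,y)\mapsto(h(x),g(x)y),\qquad h\in\mathrm{Diff}(S^n),\quad g:S^n\to\mathrm{SO}(n+1),$$
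which can be taken to be the identity on a ball, together with reflections of the handle.

We may therefore identify the middle level with $\overline Y_1$, in such a way that each $a_v(s_0)$ is Legendrian with its canonical framing.

*Step 2: loose charts.* Choose a point of $S^n$ outside the disc $D$ of Lemma 3.2. A small ball in $O_v$ about its image meets the spheres $a_v(s)$ only in their stationary part. Apply (H5) in this ball, making the same change for every $s$. The smooth bundle obtained by surgery is unchanged.

Now $a_v(s_0)$ is a loose Legendrian, and its loose chart is fixed throughout the family. Take the tubular neighborhood defining $a_v(s_0)$ to be a standard contact neighborhood in $J^1S^n$.

*Step 3: formal Legendrian structures.* Along the zero section, the derivative of $a_v(s)$ is a bundle isomorphism
$$G(s):TJ^1S^n|_{S^n}\to a_v(s)^*TO_v .$$
Pull back the almost contact structure of $O_v$ by $G(s)$. This gives a family of almost contact structures on the source, which is standard for $s=s_0$ and standard outside $D$.

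The obstruction to deforming this family to the standard one, relative to those subsets, is a single class in
$$\pi_{2n-1}\big(\mathrm{SO}(2n+1)/\mathrm U(n)\big)\cong\pi_{2n-1}(\mathrm{SO}/\mathrm U)\cong\pi_{2n}(\mathrm O).$$
The first isomorphism holds because $\mathrm{SO}(2n+1)/\mathrm U(n)=\mathrm{SO}(2n+2)/\mathrm U(n+1)$ and the degree is in the stable range. The second is Bott periodicity. The group has order at most 2.

Precomposing $a_v$ with a map of degree 2 doubles the obstruction, and so kills it. We make this replacement for every $v$. The bundle obtained by surgery becomes $q^*E^\Gamma$.

Lift the deformation of almost contact structures to a homotopy $G_t(s)$ of bundle isomorphisms. It starts at $G(s)$, it ends at an isomorphism of almost contact structures, and it is stationary for $s=s_0$ and outside $D$. Restricting $G_t(s)$ to $TS^n$ makes $a_v(s)$ a family of formal Legendrian embeddings. The framing assigned to it in §2.4 is the given one, because $G_t(s)$ transports the framing.

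*Step 4: surgery.* Regard this family as a $D^{n-1}$-family that is constant over the boundary. It has a fixed loose chart. Apply (H4) in the contact manifold $O_v$. We obtain a formally isotopic family $\lambda_v(s)$ of genuine Legendrian spheres in $O_v$, with $\lambda_v(s_0)=a_v(s_0)$.

The sets $O_v$ are disjoint. Hence $\bigcup_v\lambda_v(s_v)$ is an embedded Legendrian link for every $(s_v)\in B$. Attach Weinstein handles along these links. By §2.4, the upper ends form a bundle of contact manifolds whose underlying smooth bundle is $q^*E^\Gamma$, compactified at $\infty$. It contains the product of $B$ with a Darboux ball about $\infty$.

Over the base point of $B$, the cobordism from $S^d$ consists of subcritical handles and handles attached along a loose link. It is smoothly a product, since the handles cancel in pairs. By (H2) its upper end is the standard $S^d$. Now §2.1 gives the lift. ∎

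### 3.4. Proof of Theorem A

The map $q$ has degree $2^{2k}$. By Proposition 3.3, the Hurewicz image of $z_\Gamma$ comes from the rational homology of $B\mathrm{Cont}_c(\mathbf R^d)$. By Lemma 2.2, the class $z_\Gamma$ itself comes from its rational homotopy.

Let $\Gamma$ run through a set of graphs forming a basis of $\mathcal A_k$. By Watanabe's theorem the $z_\Gamma$ are linearly independent. Looping, we obtain
$$\dim\,\mathrm{im}\big(\pi_j\mathrm{Cont}_c(Q)\otimes\mathbf Q\to\pi_j\mathrm{Diff}_c(Q)\otimes\mathbf Q\big)\ \ge\ \dim\mathcal A_k, \tag{2}$$
where $Q$ is the ball of §2.2. This ball embeds in every contact $d$-manifold.

For part (1), use the splitting $\mathrm{Diff}(S^d)\simeq\mathrm O(d+1)\times\mathrm{Diff}_c(Q)$. The classes in (2) stay independent in the second factor, while $\mathrm U(n+1)$ maps into the first. This gives the bound on the cokernel. The rational homotopy of a connected topological group injects into its homology. So $\mathrm{Cont}(S^d)$ has homology in arbitrarily high degrees.

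For part (2) it suffices to show that
$$\pi_j\mathrm{Diff}_c(Q)\otimes\mathbf Q\to\pi_j\mathrm{Diff}_c(Y)\otimes\mathbf Q$$
is injective. Note that $j$ is odd and at least 3.

If $Y$ is a homotopy sphere, the complement of an open disc in $Y$ is a disc. Evaluation on a frame gives a fibration sequence
$$\mathrm{Diff}_c(Q)\to\mathrm{Diff}(Y)\to\mathrm{Fr}(Y).$$
The frame bundle is an $\mathrm O(d)$-bundle over an odd-dimensional homotopy sphere, so its rational homotopy lies in odd degrees. Hence $\pi_{j+1}\mathrm{Fr}(Y)\otimes\mathbf Q=0$, which gives injectivity.

If $Y$ is an open subset of a homotopy sphere, extend diffeomorphisms by the identity and use the previous case.

Finally, let $\Sigma\to Y$ be an $r$-fold cover by a homotopy sphere. A family supported in $Q$ lifts to a family supported in $r$ disjoint balls. The lift represents $r$ times the class supported in one ball. A null-homotopy in $\mathrm{Diff}(Y)$ lifts to $\mathrm{Diff}(\Sigma)$, so injectivity follows from the first case. ∎

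## 4. Hatcher's bundles

Let $(Y,\xi)$ be closed of dimension $d=2n+1\ge8k+3$, so that $n\ge4k+1$. We may assume that $Y$ is connected. Put $r=2k+2$ and $B=S^{4k}$. For a real vector bundle $V$, write $\mathrm{ph}_k(V)=\mathrm{ch}_{2k}(V\otimes\mathbf C)$.

### 4.1. Higher torsion

We use the following properties of higher Franz–Reidemeister torsion [Ig1, Ig2]. To every smooth bundle $E\to B$ with compact fiber it assigns a class $\tau_k(E)\in H^{4k}(B;\mathbf R)$. The class is natural under pullback, and so vanishes on trivial bundles.

Suppose $X$ is built from a collar on a bundle $E_0$ of closed manifolds by attaching bundles of handles, whose cores are the disc bundles of vector bundles $V_i$. Then
$$\tau_k(X)-\tau_k(E_0)=c_k\sum_i(-1)^{\operatorname{rank}V_i}\,\mathrm{ph}_k(V_i), \tag{3}$$
where $c_k$ is a nonzero rational multiple of $\zeta(2k+1)$. This follows from additivity and the formula for the torsion of a linear sphere bundle.

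### 4.2. A bundle in the kernel of $J$

Choose a vector bundle of rank $2k+1$ on $S^{4k}$ with $\mathrm{ph}_k\ne0$, and add a trivial line. An oriented spherical fibration with fiber $S^{2k+1}$ is rationally classified by its Euler class, which vanishes here. After passing to a multiple, we obtain a bundle $V$ of rank $r$ with $\mathrm{ph}_k(V)\ne0$, together with a map
$$g:S(V)\to S^{r-1}$$
that is a homotopy equivalence on each fiber.

Since $n+1-r\ge2k$, there is a complex bundle $\nu$ of rank $n+1-r$ such that $(V\otimes\mathbf C)\oplus\nu$ is trivial. The pair $(V,\nu)$ defines a bundle of Weinstein handles of index $r\le n$. Its core bundle is $V$, and its cocore bundle is $V'=V\oplus\nu_{\mathbf R}$. Because $V\oplus V'$ is trivial,
$$\mathrm{ph}_k(V')=-\mathrm{ph}_k(V). \tag{4}$$

### 4.3. Attaching the handles

Use (H1) to create a pair of handles of indices $r-1$ and $r$ in the trivial cobordism on $Y$, and keep only the lower handle. Let $(Y_1,\xi_1)$ be the upper end of the resulting cobordism. Let $N\cong S^{r-1}\times\mathbf R^{d-r+1}$ be a neighborhood of the attaching sphere of the discarded handle. That sphere is isotropic with trivial conformal symplectic normal bundle, so $\xi_1|_N$ is stably trivial.

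**Lemma.** *The map $g$ is homotopic to a map $f:S(V)\to N$ that is an isotropic embedding on each fiber, and whose conformal symplectic normal bundle is isomorphic to the pullback of $\nu$.*

*Proof.* We have $4k+2(r-1)=8k+2<d$. By general position, $g$ is homotopic to a fiberwise embedding $f$.

Let $T$ be the vertical tangent bundle of $S(V)$. The complex bundles $(T\otimes\mathbf C)\oplus\nu$ and $f^*\xi_1$ have rank $n$ and are stably trivial. Since $\dim S(V)=6k+1\le2n$, they are isomorphic. Restricting an isomorphism to $T$ gives an isotropic monomorphism with normal bundle $\nu$.

The Stiefel manifold of $(r-1)$-frames in $\mathbf R^d$ is $(d-r)$-connected, and $6k+1\le d-r$. So this monomorphism is homotopic to the vertical derivative of $f$. We have obtained a family of formal isotropic embeddings of spheres of dimension $r-1<n$.

Apply (H3), first over the base point of $S^{4k}$ and then over the top cell, where $V$ is trivial. The formal isotopy carries along the identification of the normal bundle with $\nu$. ∎

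### 4.4. Proof of Theorem B

Attach the handles of §4.2 along $f$. We obtain a bundle $X$ of subcritical Weinstein cobordisms from $E_0=Y\times B$ to a bundle $E_1$ of contact manifolds.

In each fiber the attaching sphere is homotopic in $N$, up to orientation, to the sphere $S^{r-1}\times\{0\}$. By general position it is isotopic to that sphere. So the two handles cancel smoothly, and the fiber of $X$ is a product. By (H2) the fiber of $E_1$ is $(Y,\xi)$. Thus $E_1$ defines a class in
$$\pi_{4k}B\mathrm{Cont}(Y)=\pi_{4k-1}\mathrm{Cont}(Y).$$

Apply (3) from each end of $X$. The handle of index $r-1$ is constant in the family and contributes nothing. Seen from $E_0$, the other handle has core $V$, of even rank $r$. Seen from $E_1$, it has core $V'$, of even rank $d+1-r$. Hence
$$\tau_k(X)=c_k\,\mathrm{ph}_k(V),\qquad \tau_k(X)-\tau_k(E_1)=c_k\,\mathrm{ph}_k(V').$$
By (4),
$$\tau_k(E_1)=2c_k\,\mathrm{ph}_k(V)\ne0 .$$
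Pulling back by a self-map of $S^{4k}$ of nonzero degree multiplies this class by the degree. So no nonzero multiple of $E_1$ is smoothly trivial. ∎
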